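\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Ost}{\widetilde{{\rm O}}^+}
\newcommand{\DL}{\mathcal{D}_{L}}
\newcommand{\FL}{\mathcal{F}_{L}}
\newcommand{\FLp}{\mathcal{F}_{L,p}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xb}{\bar{\mathcal{X}}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\cov}{{\rm covol}}
\newcommand{\Spin}{{\rm Spin}}

\begin{document}

\title[Stable orthogonal modular varieties in positive characteristic]
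{Finiteness of stable orthogonal modular varieties of non-general type, uniformly in the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FL$ be the modular variety attached to the stable orthogonal group of an even lattice $L$ of signature $(2,n)$.
We prove that for each $n\geq3$, with finitely many exceptions for $L$,
the reduction of $\FL$ is of general type at every odd prime $p$ with $p^2\nmid\det L$.
For the primes $p>n+3$ among these, a single finite set of exceptions serves for all $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main result}

The purpose of this article is to carry Ma's finiteness theorem for orthogonal modular varieties over to positive characteristic,
with a set of exceptions that does not depend on the characteristic.

Let $L$ be an even lattice of signature $(2,n)$ with $n\geq3$, and put $A_L=L^\vee/L$.
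Let $\DL$ be a connected component of
\[
\{\C\omega\in\mathbb{P}(L\otimes\C)\mid(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.
\]
We write $\Ost(L)$ for the group of isometries of $L$ which preserve $\DL$ and act trivially on $A_L$, and set
\[
\FL=\Ost(L)\backslash\DL .
\]
Call a prime $p$ \textit{admissible} for $L$ if $p$ is odd and $p^2\nmid|A_L|$.
At such a prime the integral canonical models of Kisin \cite{Ki1} and Madapusi Pera \cite{MP1} provide a reduction $\FLp$ of $\FL$.
It is an irreducible variety of dimension $n$ over $\Fpb$ (see \S\ref{sec:models}).
We also regard $p=0$ as admissible, with $\mathcal{F}_{L,0}=\FL$.

Since resolution of singularities is not assumed, we use the birational definition of general type (cf.~\cite{Lu}).
A rational pluricanonical form is \textit{everywhere regular} if it is regular at every divisorial valuation of the function field.
A variety of dimension $n$ is \textit{of general type} if the dimension of the space of such $m$-canonical forms
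grows like $m^n$ for sufficiently divisible $m$.
This implies that every normal projective model has big canonical divisor,
and it is the usual notion whenever a smooth projective model exists.

\begin{theorem}\label{main}
$(1)$ For each $n\geq3$, all but finitely many even lattices $L$ of signature $(2,n)$
have the property that $\FLp$ is of general type for every admissible $p$.

$(2)$ Among the even lattices of all signatures $(2,n)$, $n\geq3$, all but finitely many
have the property that $\FLp$ is of general type for $p=0$ and for every admissible $p>n+3$.
\end{theorem}

For $p=0$, finiteness was proved by Ma, first for $n\geq15$ in \cite{Ma1} and then for $n\geq9$ in \cite{Ma2} Theorem 1.3.
His method extends that of Gritsenko--Hulek--Sankaran \cite{GHS1}, \cite{GHS2}.
It rests on the fact that a toroidal compactification of $\FL$ has canonical singularities when $n\geq9$,
a range recently extended to $n\geq6$ by Horinaga--Maeda \cite{HM1}.
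See \cite{HM2} and \cite{MS} for other recent results on the Kodaira dimension.
All these works are over $\C$.

Spreading out shows that if $\FL$ is of general type, then so is $\FLp$ for $p$ outside an unspecified finite set depending on $L$.
This gives no finiteness statement at any given prime.
The main difficulty lies at the primes $p\leq n+3$, where stabilizers can have order divisible by $p$.
The Reid--Tai criterion is then unavailable, fixed loci can be non-reduced,
and we cannot assume that they lift to characteristic $0$.

For $L=2U\oplus2E_8\oplus\langle-2d\rangle$, the variety $\FLp$ is birational to
the moduli space of primitively polarized $K3$ surfaces of degree $2d$ over $\Fpb$ (\cite{MP2} \S5).

\begin{corollary}\label{K3}
There is an absolute constant $d_0$ such that for $d\geq d_0$
the moduli space of primitively polarized $K3$ surfaces of degree $2d$ is of general type
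in every odd characteristic $p$ with $p^2\nmid d$.
If moreover $p\geq23$, it suffices that $d>61$.
\end{corollary}

The last assertion follows from \cite{GHS1} and Proposition \ref{large primes} below.

\begin{remark}
Ideally one would have a single finite set of exceptions for all $n$ and all admissible $p$.
We do not prove this: at the primes $p\leq n+3$ our bound on $|A_L|$ depends on $n$ and is not explicit.
Nor do we treat $p=2$ or the primes with $p^2\mid|A_L|$.
Some lower bound on $n$ is necessary.
The lattice $U\oplus\langle2p\rangle$ gives a quotient of the modular curve $Y_0(p)$,
and all components of its reduction modulo $p$ are rational.
\end{remark}

\subsection{Reduction of primes}\label{ssec:reduction}

Theorem \ref{main} splits into a statement about one characteristic at a time and a specialization statement.

\begin{theorem}\label{one prime}
Fix $n\geq3$, and let $p$ be $0$ or an odd prime.
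There is a constant $C(n,p)$ such that $\FLp$ is of general type whenever $L$ has signature $(2,n)$,
$p$ is admissible for $L$, and $|A_L|\geq C(n,p)$.
\end{theorem}

\begin{proposition}\label{large primes}
If $\FL$ is of general type, then so is $\FLp$ for every admissible $p>n+3$.
\end{proposition}

Lattices of given rank and bounded determinant are finite in number.
For fixed $n$ we apply Theorem \ref{one prime} to $p=0$ and to the finitely many odd primes $p\leq n+3$,
and Proposition \ref{large primes} to the other primes.
This gives Theorem \ref{main} (1).
Part (2) follows from Proposition \ref{large primes},
using \cite{Ma2} Theorem 1.3 for $n\geq9$ and the case $p=0$ of Theorem \ref{one prime} for $3\leq n\leq8$.

Proposition \ref{large primes} is proved in \S\ref{ssec:cpt}. We next explain the proof of Theorem \ref{one prime}.

\subsection{The two estimates}\label{ssec:two}

Throughout the article we put
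\[
N=n+2,\qquad \rho=|A_L|^{1/N}.
\]
In \S\ref{sec:models} we write $\FL=X/G$, where $X$ is a neat cover of level $4$ and $|G|$ is bounded in terms of $n$.
Let $\bar X$ be a smooth toroidal compactification of $X$ as chosen there, with boundary divisor $\Delta$.
Consider the divisor
\begin{equation}\label{eqn:H}
\sum_{\substack{v\in L\\ 0<-(v,v)\leq\rho}}v^\perp\ +\sum_{\substack{v\in L^\vee\\ 0<-(v,v)\leq1/\rho}}v^\perp
\end{equation}
on $\DL$. The vectors are not required to be primitive, so a hyperplane may occur many times.
This divisor descends to $X$. We let $H$ be its closure in $\bar X$ and put
\[
\Theta=H+\lfloor\sqrt\rho\rfloor\Delta .
\]
This is a $G$-invariant effective divisor. The first estimate says that it is globally small.

\begin{theorem}\label{bigness}
If $\rho$ is sufficiently large in terms of $n$, then $50K_{\bar X}-\Theta$ is big.
\end{theorem}

Let $k=\Fpb$, or $k=\C$ if $p=0$. Let $\bar X_k$ and $\Theta_k$ be the reductions of $\bar X$ and $\Theta$.
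For $\gamma\in G$ let $I_\gamma$ be the ideal sheaf of the fixed \textit{scheme} of $\gamma$ in $\bar X_k$.
An \textit{arc} is a $k$-morphism $a\colon{\rm Spec}\,k[[t]]\to\bar X_k$,
and $\ord_a$ denotes the $t$-adic order of the pullback of an ideal or an effective Cartier divisor.
The second estimate says that $\Theta_k$ is large along every fixed scheme.

\begin{theorem}\label{fixed}
There is a constant $c=c(n,p)>0$ such that, if $p$ is admissible for $L$ and $\rho$ is sufficiently large in terms of $n$ and $p$, then
\[
\ord_a\Theta_k\ \geq\ c\sqrt\rho\cdot\ord_aI_\gamma
\]
for every $\gamma\ne1$ in $G$ and every arc $a$.
\end{theorem}

Theorem \ref{one prime} is derived as follows.
Let $\rho$ be so large that both theorems apply and $c\sqrt\rho\geq50n|G|$.
Theorem \ref{fixed} shows in particular that $G$ acts faithfully on $\bar X_k$.
By Theorem \ref{bigness} and semicontinuity, $50K_{\bar X_k}-\Theta_k$ is big.
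Its section ring therefore has transcendence degree $n+1$, and so does the subring of $G$-invariants.
An invariant element of degree $m$ is a $50m$-canonical form whose divisor is $\geq m\Theta_k$.
By Theorem \ref{fixed} and Proposition \ref{wild} in the Appendix,
it is an everywhere regular form on $\bar X_k/G$. Hence $\FLp$ is of general type.

Theorem \ref{bigness} is proved in \S\ref{sec:bigness} by applying Poisson summation to Kudla's Green function \cite{Ku}.
It is a quantitative form of the known fact that the Hodge class is a positive combination of Heegner divisors (see \cite{BHK}).
The use of such relations in characteristic $p$ goes back to Maulik \cite{Mau}.
Theorem \ref{fixed} is proved in \S\ref{sec:fixed}.
Its uniformity in $L$ comes from embedding all lattices of signature $(2,n)$ into one unimodular lattice,
a device used by She \cite{Sh} for the Shafarevich conjecture.

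\section{Integral models}\label{sec:models}

For each odd prime $p$ we fix an embedding into $\C$ of the strict henselization $R$ of $\Z_{(p)}$.
Its residue field is $k=\Fpb$. For $p=0$ we put $R=k=\C$.

\subsection{Level structures}\label{ssec:level}

By \cite{Ni} \S1.12 there is an even unimodular lattice $\Lambda$ of signature $(2,n')$, depending only on $n$,
into which every even lattice $L$ of signature $(2,n)$ embeds primitively.
We fix such an embedding.
Then $L^\perp$ is negative-definite with $|\det L^\perp|=|A_L|$,
and orthogonal projection identifies $\Lambda/L^\perp$ with $L^\vee$.
Extension by the identity on $L^\perp$ embeds $\Ost(L)$ into $\Ost(\Lambda)$.

Let $C(L)$ be the Clifford algebra of $L$. For an integer $\ell\geq3$ put
\[
\Gamma_L(\ell)=\Spin(L\otimes\Q)\cap(1+\ell C(L)).
\]
This group embeds into $\Ost(L)$ as a neat normal subgroup of finite index. We set
\[
X=X_L=\Gamma_L(\ell)\backslash\DL,\qquad G=G_L=\Ost(L)/\Gamma_L(\ell),
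\]
and use the same notation for $\Lambda$. Unless stated otherwise, $\ell=4$.

\begin{lemma}\label{group}
For every $\ell\geq3$ the map $G_L\to G_\Lambda$ is injective.
A nontrivial element of odd order in $G_\Lambda$ is represented by an element of $\Spin(\Lambda)(\Z)$
and acts nontrivially on $\Lambda/\ell\Lambda$.
\end{lemma}

\begin{proof}
An element of $\Gamma_\Lambda(\ell)$ fixing $L^\perp$ pointwise lies in $\Spin(L\otimes\Q)$.
It then lies in $\Gamma_L(\ell)$, because $C(L)$ is a direct summand of $C(\Lambda)$.
For the second assertion, note that the cokernel of $\Spin(\Lambda)(\Z)\to{\rm O}(\Lambda)$
and the kernel of $\Spin(\Lambda)(\Z/\ell)\to{\rm O}(\Lambda/\ell\Lambda)$ are $2$-groups.
\end{proof}

In particular, at level $4$ the order of $G_L$ is bounded in terms of $n$.

\subsection{Models and compactifications}\label{ssec:cpt}

The variety $X$ is a connected component of a ${\rm GSpin}$ Shimura variety.
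We use the following results: see \cite{Ki1}, \cite{MP1} and \cite{AGHM} \S4 for (1), and \cite{MP3} \S4 for (2) and (3).

\begin{theorem}[Kisin, Madapusi Pera]\label{models}
Let $p$ be admissible for $L$ and let $\ell$ be invertible in $R$.

$(1)$ The variety $X$ has a canonical model $\X=\X_L$ over $R$, to which the action of $G$ extends.
It is \'etale locally isomorphic to the quadric of isotropic lines in $L\otimes R$.
Change of level gives finite \'etale maps, and $X_L\to X_\Lambda$ extends to an equivariant morphism $\X_L\to\X_\Lambda$.

$(2)$ For a cofinal family of smooth projective $\Ost(L)$-admissible fans,
the toroidal compactification $\bar X$ extends to a flat projective $R$-scheme $\Xb\supset\X$ with $G$-action.
It is smooth over $R$ along the boundary $\Delta$, which is a relative normal crossing divisor.

$(3)$ The completion of $\Xb$ along a stratum $S$ of $\Delta$ is isomorphic to
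the completion of a direct sum of line bundles over $S$ along the zero section,
equivariantly for the stabilizer of $S$ in $G$.
Over a $0$-dimensional cusp, $S$ is a torsor under a torus.
Over a $1$-dimensional cusp, $S$ is a torsor under an abelian scheme $\mathcal{A}\to B$.
Here $B$ is a modular curve, \'etale over the moduli stack of elliptic curves,
and $\mathcal{A}$ is prime-to-$p$ isogenous to the $(n-2)$-th power of the universal elliptic curve $E$.
\end{theorem}

The description of the boundary is the same whether or not $p$ divides $|A_L|$.
Indeed, since $p^2\nmid|A_L|$, every primitive isotropic sublattice of rank $j$ in $L\otimes\Z_{(p)}$
lies in an orthogonal summand isomorphic to $jU$.
So the boundary data have level prime to $p$,
and the charts of \cite{MP3}, which are defined by normalization, are the smooth schemes in (3).

After a barycentric subdivision we may assume that the components of $\Delta$ are smooth
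and that distinct components in one $G$-orbit are disjoint.

By (1), the scheme $\Xb$ is regular. It is smooth over $R$ if $p\nmid|A_L|$.
Otherwise it is smooth outside finitely many interior points of the special fibre,
where it has an equation $Q(z_0,\dots,z_n)=p$ with $Q$ a unimodular quadratic form.
We call these points \textit{nodes}.
Thus the special fibre $\bar X_k$ is connected and normal, hence irreducible.
We define
\[
\FLp=\X_k/G .
\]
This does not depend on $\ell$.
The divisor $\Theta_k$ of \S\ref{ssec:two} is the special fibre of the closure of $\Theta$ in $\Xb$.

\begin{proof}[Proof of Proposition \ref{large primes}]
Choose a prime $\ell\nmid2|A_L|$ which is a primitive root modulo $p$.
Since $p-1>N$, the order of ${\rm GL}(L/\ell L)$ is prime to $p$.
An element of order $p$ in $G_L$ would therefore act trivially on
$\Lambda/\ell\Lambda=L/\ell L\oplus L^\perp/\ell L^\perp$, contrary to Lemma \ref{group}.
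So $|G_L|$ is prime to $p$, and Proposition \ref{tame} applies to the image of $G_L$ in ${\rm Aut}(\Xb)$.
\end{proof}

\subsection{Special endomorphisms}\label{ssec:special}

We recall the following from \cite{MP1} \S\S5--6 and \cite{AGHM} \S4.
The scheme $\X_\Lambda$ carries the Kuga--Satake abelian scheme $A$.
For each prime $l\ne p$ there is a $G_\Lambda$-equivariant lisse sheaf $\VV_l\subset{\rm End}(T_lA)$ with fibre $\Lambda\otimes\Z_l$.
For a connected scheme $T\to\X_\Lambda$ one has the group $\Lambda(T)\subset{\rm End}(A_T)$ of \textit{special endomorphisms}.
\begin{itemize}
\item With our sign convention, $\Lambda(T)$ is a negative-definite even lattice.
It embeds isometrically into the fibres of $\VV_l$.
At a complex point $\C\omega$ it equals $\Lambda\cap\omega^\perp$.
\item An endomorphism of $A_T$ is special if it is so at one geometric point.
\item Special endomorphisms of given norm are parametrized by a finite unramified $\X_\Lambda$-scheme.
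For $y\in\X_\Lambda(k)$ and $v\in\Lambda(y)$,
the locus over which $v$ deforms is defined by one equation $f_v$ in the completed local ring at $y$.
\item We have $L^\perp\subset\Lambda(\X_L)$, and $G_L$ acts trivially on this sublattice.
\end{itemize}

Let $x\in\X_L(k)$. The sublattice $L^\perp\subset\Lambda(x)$ is primitive.
At $l\ne p$ this is seen in $\VV_l$, and at $p$ it holds because $p^2\nmid\det L^\perp$.
We put
\[
L(x)=\{v\in\Lambda(x)\mid v\perp L^\perp\},\qquad L^*(x)=\Lambda(x)/L^\perp ,
\]
and regard $L^*(x)$ as a lattice in $L(x)\otimes\Q$ by orthogonal projection.
At a complex point these are $L\cap\omega^\perp$ and $L^\vee\cap\omega^\perp$.
Up to a unit, the pullback of $f_v$ to $\X_L$ depends only on the class of $v$ in $L^*(x)$.

\begin{lemma}\label{equation}
At $x$, the closure of $H$ in $\X_L$ has the equation
\[
\prod_{\substack{v\in L(x)\\ 0<-(v,v)\leq\rho}}f_v\ \cdot\prod_{\substack{v\in L^*(x)\\ 0<-(v,v)\leq1/\rho}}f_v .
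\]
\end{lemma}

\begin{proof}
Fix representatives for $(L^\perp)^\vee/L^\perp$.
Each element of $L^*(x)$ has a unique lift to $\Lambda(x)$ whose projection to $(L^\perp)^\vee$ is one of them.
Hence the two index sets are the fibres of finite unramified $\X_L$-schemes,
whose generic fibres give the two sums in \eqref{eqn:H}.

It remains to see that, for $p>0$, these schemes have no component lying over the whole special fibre.
Such a component would give a nonzero vector in $L\otimes\Q_2$ with finite orbit under the monodromy group of $\X_{L,k}$.
But the covers of level $2^j$ have irreducible special fibres, so this monodromy group is the closure of $\Gamma_L(4)$.
It is Zariski dense in ${\rm SO}(L\otimes\Q_2)$ and has no such orbit.
\end{proof}

We will count lattice vectors by the following form of Minkowski's theorem.
If $P$ is a Euclidean lattice of rank $r\leq N$, then
\begin{equation}\label{eqn:count}
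\#\{v\in P\mid 0<|v|\leq t\}\ \geq\ c_N\,\frac{t^r}{\cov(P)}-1
\end{equation}
for all $t>0$, where $c_N>0$ depends only on $N$. We apply this also to negative-definite lattices.

\section{Proof of Theorem \ref{bigness}}\label{sec:bigness}

In this section we work over $\C$. The constants $c_i$ and $C$ are positive and depend only on $n$.

\subsection{A Green function}

Let $\mathcal{L}$ be the tautological line bundle on $\DL$ with the metric $(\omega,\bar\omega)$.
Its curvature form is $\Omega=-dd^c\log(\omega,\bar\omega)$, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$.
For $v\in V=L\otimes\R$ we define functions on $\DL$ by
\[
h(v)=\frac{2|(v,\omega)|^2}{(\omega,\bar\omega)},\qquad \|v\|^2=2h(v)-(v,v).
\]
Thus $h(v)$ is the norm of the projection of $v$ to the positive plane $\langle{\rm Re}\,\omega,{\rm Im}\,\omega\rangle$,
and $\|\cdot\|$ is the Euclidean norm obtained by reversing the sign on the complement of that plane.
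For $b>0$ and $v\neq0$, Kudla's Green function (\cite{Ku} \S11) is
\[
\xi_b(v)=e^{\pi b(v,v)}\int_1^\infty e^{-2\pi bt\,h(v)}\frac{dt}{t}\ \geq0 .
\]A tangent vector at $\C\omega$ is represented by a vector $u\in\langle\omega,\bar\omega\rangle^\perp$.
The Kudla--Millson form \cite{KM} is the $(1,1)$-form $\varphi_b(v)$ given, for $(u,\bar u)=-1$, by
\[
\varphi_b(v)(u,\bar u)=\bigl(4\pi b|(v,u)|^2-1\bigr)e^{-\pi b\|v\|^2}\,\Omega(u,\bar u).
\]
These satisfy the equation of currents
\begin{equation}\label{eqn:Green}
dd^c\xi_b(v)+e^{\pi b(v,v)}[v^\perp]=\varphi_b(v),
\end{equation}
where $v^\perp$ is empty if $(v,v)\geq0$.
To check the constants, normalize $(\omega,\bar\omega)=2$ at the given point.
In the direction $u$, and away from $v^\perp$, we have $\partial\bar\partial\log h=1/2$ and $|\partial h|^2=h\,|(v,u)|^2$.
Now differentiate $\partial\xi_b(v)=-e^{-\pi b\|v\|^2}\partial\log h$,
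and use the Poincar\'e--Lelong formula along $v^\perp$.

We define the $\Ost(L)$-invariant function
\[
\Psi=\sum_{0\ne v\in L}\xi_{1/\rho}(v)+\sum_{0\ne v\in L^\vee}\xi_\rho(v).
\]

\begin{lemma}\label{current}
The function $\Psi$ is locally integrable, and $2\Omega-dd^c\Psi\geq e^{-\pi}[H]$ on $X$.
\end{lemma}

\begin{proof}
The inequality $\int_1^\infty e^{-st}dt/t\leq e^{-s}\log(1+1/s)$ gives
\[
\xi_b(v)\leq e^{-\pi b\|v\|^2}\log\Bigl(1+\frac{1}{2\pi b\,h(v)}\Bigr).
\]
The map $v\mapsto\log h(v)$ from $V\setminus\{0\}$ to $L^1_{\rm loc}$ is continuous, and $h$ is homogeneous in $v$.
So the integral of the logarithmic factor over a compact set is bounded uniformly for $0\ne v\in L^\vee$.
Hence both series converge in $L^1_{\rm loc}$.

Fix $\omega$ and $u$, and view $\varphi_b$ as a function on the Euclidean space $(V,\|\cdot\|)$.
Writing $u=u_1+iu_2$, we have $|(v,u)|^2=(v,u_1)^2+(v,u_2)^2$ and $\|u_1\|^2+\|u_2\|^2=1$.
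The Hermite function $(4\pi s^2-1)e^{-\pi s^2}$ is minus its own Fourier transform.
Therefore the Fourier transform of $\varphi_b$ is $-b^{-N/2}\varphi_{1/b}$.
Here the transform may be taken with respect to $(\ ,\ )$,
since $\varphi_b$ is invariant under $-1$ on the negative subspace.
As $\cov(L)=|A_L|^{1/2}=\rho^{N/2}$, Poisson summation gives
\[
\sum_{v\in L}\varphi_{1/\rho}(v)+\sum_{v\in L^\vee}\varphi_\rho(v)=0 .
\]
The two terms with $v=0$ are each equal to $-\Omega$. Summing \eqref{eqn:Green}, we obtain
\[
2\Omega-dd^c\Psi=\sum_{0\ne v\in L}e^{\pi(v,v)/\rho}[v^\perp]+\sum_{0\ne v\in L^\vee}e^{\pi\rho(v,v)}[v^\perp].
\]
The vectors occurring in \eqref{eqn:H} have coefficient at least $e^{-\pi}$.
\end{proof}

\subsection{Growth at the boundary}

Take a unit polydisc around a smooth point of $\Delta$ in which $\Delta=\{q=0\}$.

\begin{lemma}\label{growth}
For small $|q|$ we have $\Psi\geq c_1\rho\log|q|^{-2}-C$.
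\end{lemma}

\begin{proof}
Write $q=e^{2\pi i\tau}$ and $y={\rm Im}\,\tau$, and fix the other coordinates.
We obtain a holomorphic map $f$ from the upper half plane to $\DL$ with $f(\tau+1)=\gamma f(\tau)$,
where $\gamma\in\Ost(L)$ is unipotent and $\gamma\ne1$.
By the Schwarz lemma, $\gamma$ moves $f(\tau)$ by a distance $O(1/y)$.
Hence, for the norm $\|\cdot\|$ at $f(\tau)$,
the singular values of $\gamma$ other than $1$ come in pairs $e^{\pm\delta}$ with $\delta=O(1/y)$.
Since ${\rm tr}\,\gamma=N$, the Hilbert--Schmidt norm satisfies
\[
\|\gamma-1\|_{HS}^2=\|\gamma\|_{HS}^2-N\leq(C/y)^2 .
\]

Let $M=L\cap(\gamma-1)V$. Its rank $r$ is at least $2$, because $\log\gamma$ is skew and nonzero.
The bilinear form identifies $V/M^\perp$ isometrically with the Euclidean dual of $M\otimes\R$,
and it identifies the image of $L^\vee$ with ${\rm Hom}(M,\Z)$.
So this image has covolume $\cov(M)^{-1}$.
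Since $\gamma$ acts trivially on $A_L$, the isomorphism $\gamma-1\colon V/M^\perp\to M\otimes\R$ maps this image into $M$.
It follows that $\cov(M)^2\leq(C/y)^r$, so that $\cov(M)\leq C/y$ for $y\geq C$.

By \eqref{eqn:count}, the lattice $L$ has at least $c_2\rho y-1$ nonzero vectors with $\|v\|^2\leq\rho$.
As $h(v)\leq\|v\|^2$, each of them satisfies
\[
\xi_{1/\rho}(v)\geq\int_1^2e^{-\pi(2t-1)\|v\|^2/\rho}\frac{dt}{t}\geq e^{-3\pi}\log2 .
\]
Finally, $\log|q|^{-2}=4\pi y$.
\end{proof}

\subsection{Completion of the proof}

By \cite{Mu}, the bundle $\mathcal{L}$ has a canonical extension to $\bar X$.
It is big, it satisfies $K_{\bar X}=n\mathcal{L}-\Delta$,
and a local frame $s$ near a smooth point of $\Delta$ has $\log\|s\|=O(\log\log|q|^{-1})$.

By Lemma \ref{current}, the functions $\psi=-2\log\|s\|^2-\Psi$ are the local weights of a singular metric on $2\mathcal{L}|_X$
with curvature $\geq e^{-\pi}[H]$.
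By Lemma \ref{growth}, the function $\psi-\frac12c_1\rho\log|q|^2$ is bounded above near a smooth point of $\Delta$,
so it extends there as a plurisubharmonic function.
Plurisubharmonic functions also extend across the singular locus of $\Delta$, which has codimension $2$.
We obtain a closed positive current on $\bar X$ in the class of $2\mathcal{L}$
which dominates $e^{-\pi}[H]+\frac12c_1\rho[\Delta]$.
Hence
\[
2e^\pi\mathcal{L}-H-c_3\rho\Delta
\]
is pseudo-effective. Since $50n>2e^\pi$, the divisor
\[
50K_{\bar X}-\Theta=50n\mathcal{L}-H-(50+\lfloor\sqrt\rho\rfloor)\Delta
\]
is big as soon as $c_3\rho\geq50+\sqrt\rho$. \qed

\section{Proof of Theorem \ref{fixed}}\label{sec:fixed}

In this section the constants $c_i$ and $C_i$ are positive and depend only on $n$ and $p$.
Since $I_{\gamma^j}\subset I_\gamma$, we may assume that $\gamma$ has prime order.

\subsection{Fixed loci in the unimodular case}

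Let $\gamma\in G_\Lambda$ have prime order,
and let $W$ be an irreducible component of its reduced fixed locus in $\X_{\Lambda,k}$.
Over $W$ we have the orthogonal decomposition
\[
\VV_2\otimes\Q=V_0\oplus V_1,\qquad V_0={\rm Ker}(\gamma-1),\quad V_1={\rm Im}(\gamma-1).
\]

\begin{proposition}\label{dichotomy}
We have $V_1\ne0$. At the geometric generic point of $W$, one of $V_0$, $V_1$ is spanned by special endomorphisms.
\end{proposition}

We will use Kisin's theorem on CM lifts (\cite{Ki2} Theorem 2.2.3 and its proof) in the following form.
Let $p>2$ and $y\in\X_\Lambda(\Fpb)$.
Let $T$ be a maximal torus of the reductive $\Q$-group of self-quasi-isogenies of $A_y$
that preserve the \'etale and crystalline Hodge tensors.
Then $y$ is isogenous, compatibly with these tensors,
to a point of the Shimura variety which lifts to characteristic $0$ together with the action of $T$.

\begin{proof}
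We begin with a remark on Hodge structures.
Let $g$ be an isometry of finite order of $\Lambda\otimes\Q$ having the period $\omega$ as an eigenvector.
If the eigenvalue is $1$, then ${\rm Im}(g-1)\perp\omega$. Otherwise ${\rm Ker}(g-1)\perp\omega$.
This proves the proposition for $p=0$,
since $W$ is then the image of a connected component of the fixed set of a lift of $\gamma$.

Let $p>0$. We first show that $V_1\neq0$ and that one of the $V_i$ is spanned by special endomorphisms at each $y\in W(k)$.
If the order of $\gamma$ is not $p$, its fixed scheme is smooth over $R$.
We lift $y$ to a fixed point in characteristic $0$ and specialize.

Suppose that $\gamma$ has order $p$.
By Lemma \ref{group} it acts nontrivially on the constant sheaf $\VV_2/4\VV_2$, so $V_1\ne0$.
By the same lemma it acts at $y$ through an automorphism $g$ of $A_y$ of finite order that preserves the tensors.
We apply Kisin's theorem to a maximal torus containing $g$.
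On the lift, the remark above shows that one of the $V_i$ is spanned by special endomorphisms.
We specialize these and transport them to $A_y$ by the quasi-isogeny.

We now pass to the generic point.
Descend a normal dense open subset of $W$, with the decomposition $V_0\oplus V_1$, to a finite field.
Replace it by a connected finite \'etale cover $W_1$
for which the Zariski closure $\Pi$ of the arithmetic monodromy group of $\VV_2\otimes\Q$ is connected.
Let $\Sigma_i$ be the set of closed points of $W_1$ at which $V_i$ is geometrically spanned by special endomorphisms.
Every closed point lies in $\Sigma_0\cup\Sigma_1$.
By the Chebotarev density theorem and the irreducibility of $\Pi$,
the Frobenius conjugacy classes of one of these sets, say $\Sigma_i$, are Zariski dense in $\Pi$.

These Frobenius elements have finite order on $V_i$,
and the orders of torsion elements of ${\rm GL}(V_i)$ over $\Q_2$ are bounded.
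Hence the image of $\Pi$ in ${\rm GL}(V_i)$ has finite exponent. Being connected, it is trivial.
By the theorem of Tate and Zarhin \cite{Za} on endomorphisms of abelian varieties over finitely generated fields,
we get $V_i\subset{\rm End}(A_{W_1})\otimes\Q_2$.
Take a geometric point $y$ over a point of $\Sigma_i$. Inside ${\rm End}(A_y)\otimes\Q_2$ we then have
\[
V_i\subset\bigl({\rm End}(A_{W_1})\cap\Lambda(y)\bigr)\otimes\Q_2=\Lambda(W_1)\otimes\Q_2 .
\]
Since $\gamma$ acts on the special endomorphisms at the geometric generic point, those lying in $V_i$ span it.
\end{proof}

For each pair $(\gamma,W)$ we choose a finite surjective morphism $W'\to W$ from a normal variety,
and a lattice $P\subset\Lambda(W')$ spanning $V_0$ or $V_1$.
This is possible because endomorphisms of abelian schemes extend over a normal base.
There are only finitely many pairs $(\gamma,W)$, and they do not depend on $L$.
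Let $I_\gamma^\Lambda$ be the ideal of the fixed scheme of $\gamma$ in $\X_{\Lambda,k}$.

\begin{lemma}\label{branches}
Let $y\in\X_\Lambda(k)$ be fixed by $\gamma$, and let $\Oh_y$ be the completed local ring of $\X_{\Lambda,k}$ at $y$.
There are ideals $\mathfrak{p}_1,\dots,\mathfrak{p}_s\subset\Oh_y$ and lattices $P_1,\dots,P_s\subset\Lambda(y)$,
with $s\leq C_1$, such that:
\begin{enumerate}
\item $(\mathfrak{p}_1\cdots\mathfrak{p}_s)^{C_1}\subset I_\gamma^\Lambda\Oh_y$;
\item $f_v\in\mathfrak{p}_j$ for every $v\in P_j$;
\item $P_j$ spans $V_0$ or $V_1$ at $y$, and $\cov(P_j)\leq C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_s$ be the points over $y$ in the disjoint union of the varieties $W'$ attached to $\gamma$.
Let $\mathfrak{p}_j$ be the kernel of $\Oh_y\to\Oh_{W',y_j}$, and let $P_j$ be the specialization of $P$ at $y_j$.
Then (2) holds because $P_j$ deforms over $\Oh_{W',y_j}$.
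By exactness of completion, $\bigcap_j\mathfrak{p}_j$ is generated by the radical of $I_\gamma^\Lambda$.
A fixed power of this radical lies in $I_\gamma^\Lambda$, since $\X_{\Lambda,k}$ is noetherian.
The remaining bounds hold because the chosen data are finite in number.
\end{proof}

\subsection{Arcs centered in the interior}\label{ssec:interior}

Let $\gamma\in G_L\subset G_\Lambda$ have prime order, and let $a$ be an arc centered at $x\in\X_L(k)$.
We may assume that $\gamma$ fixes $x$, since otherwise $\ord_aI_\gamma=0$.
We apply Lemma \ref{branches} at the image of $x$, and view $a$ also as an arc on $\X_{\Lambda,k}$.
By equivariance $I_\gamma$ contains the pullback of $I_\gamma^\Lambda$. So for some $j$ we have
\begin{equation}\label{eqn:branch}
\ord_aI_\gamma\leq C_1^2\,\ord_a\mathfrak{p}_j\leq C_1^2\,\ord_af_v\qquad\text{for all }v\in P_j .
\end{equation}
We count the factors in Lemma \ref{equation} that come from $P_j$. Let $r\geq1$ be the rank of $V_1$.
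Note that $L^\perp\subset V_0$, so that $r\leq N$.

Suppose that $P_j$ spans $V_1$. Then $P_j\subset L(x)$.
By \eqref{eqn:count} it has at least $c_NC_1^{-1}\rho^{r/2}-1$ nonzero vectors with $-(v,v)\leq\rho$.

Suppose that $P_j$ spans $V_0$. Then $L^\perp\subset P_j\otimes\Q$,
and the image $P'$ of $P_j$ in $L^*(x)$ has rank $N-r$.
The kernel of $P_j\to P'$ is a sublattice of finite index in $L^\perp$. Therefore
\[
\cov(P')\leq\cov(P_j)/\cov(L^\perp)\leq C_1\rho^{-N/2}.
\]
By \eqref{eqn:count}, the number of nonzero vectors of $P'$ with $-(v,v)\leq1/\rho$ is at least
\[
c_NC_1^{-1}\rho^{N/2}\rho^{-(N-r)/2}-1=c_NC_1^{-1}\rho^{r/2}-1 .
\]

In either case Lemma \ref{equation} and \eqref{eqn:branch} give, for large $\rho$,
\begin{equation}\label{eqn:interior}
\ord_a\Theta_k\geq c_4\sqrt\rho\cdot\ord_aI_\gamma .
\end{equation}

\subsection{Arcs centered on the boundary}

At the boundary we bound the non-reducedness of the fixed scheme directly.
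We say that a scheme has \textit{thickness} $\leq C$ if the $C$-th power of its nilradical vanishes.

\begin{lemma}\label{thickness}
At every point $x\in\Delta(k)$ fixed by $\gamma$, the fixed scheme of $\gamma$ in $\bar X_k$ has thickness $\leq C_2$.
\end{lemma}

\begin{proof}
If the order of $\gamma$ is not $p$, the fixed scheme is smooth at $x$. So let $\gamma$ have order $p$.

\textit{Step 1: reduction to the stratum.}
Let $S\subset\bar X_k$ be the stratum containing $x$.
Our choice of fans ensures that $\gamma$ preserves each component of $\Delta$ through $x$.
By Theorem \ref{models} (3) we have
\[
\Oh_x=\Oh_{S,x}[[z_1,\dots,z_d]],\qquad \gamma^*z_i=u_iz_i,\quad u_i\in\Oh_{S,x}^\times ,
\]
where $\gamma$ preserves the subring $\Oh_{S,x}$.
Let $J\subset\Oh_{S,x}$ be the ideal of the fixed scheme $S^\gamma$.
Then $I_\gamma\Oh_x$ is generated by $J$ and the elements $(u_i-1)z_i$.
Since $\gamma^p=1$, we have $(u_i-1)^p=u_i^p-1\in J$. Thus
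\[
J\,\Oh_x\subset I_\gamma\Oh_x\subset\sqrt J\,\Oh_x ,
\]
and the last ideal is radical. So it suffices to bound the thickness of $S^\gamma$.

\textit{Step 2: tori and abelian varieties.}
Suppose that $\gamma$ acts on a torsor under a torus or an abelian variety $T$ of dimension $\leq n$,
over an algebraically closed field.
The action is affine, with a linear part $\gamma_0$ satisfying $\gamma_0^p=1$.
The fixed scheme is empty or a translate of $T^{\gamma_0}$.
The image $T_1$ of $1+\gamma_0+\dots+\gamma_0^{p-1}$ is a smooth subgroup of $T^{\gamma_0}$,
and $T^{\gamma_0}/T_1\subset(T/T_1)[p]$ has order $\leq p^{2n}$.
Hence the fixed scheme has thickness $\leq p^{2n}$. This settles the $0$-dimensional cusps.

\textit{Step 3: the $1$-dimensional cusps.}
Now $S$ is an $\mathcal{A}$-torsor over the modular curve $B$, all taken over $k$.
The element $\gamma$ acts on $B$ preserving the $j$-function,
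because over $\C$ it acts through the group ${\rm SL}_2(\Z)$ of the corresponding isotropic plane.

Suppose that $\gamma$ acts nontrivially on $B$.
The length of $B^\gamma$ at a point is at most the different exponent of $B\to B/\langle\gamma\rangle$,
hence at most the order of vanishing of $dj$.
This order is bounded in terms of $p$, since $B$ is \'etale over the moduli stack of elliptic curves.
Applying Step 2 to the fibres of $S\to B$ over the fixed points, we obtain a bound for the thickness of $S^\gamma$.

Suppose that $\gamma$ acts trivially on $B$, and let $\gamma_0\in{\rm End}(\mathcal{A})$ be its linear part.
Since ${\rm End}(E)=\Z$, the endomorphism $\gamma_0-1$ is given by a diagonal integer matrix on $E^{n-2}$,
up to prime-to-$p$ isogenies of source and target.
So it is a flat surjection onto an abelian subscheme $\mathcal{A}'$,
and $\mathcal{A}/\mathcal{A}'$ is prime-to-$p$ isogenous to a power of $E$.
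On $S/\mathcal{A}'$ the element $\gamma$ acts as translation by a $p$-torsion section of $\mathcal{A}/\mathcal{A}'$.
This section vanishes, since a point of order $p$ in $E(k(B))$ would make $j$ a $p$-th power in $k(B)$, whereas $dj\ne0$.
Hence $s\mapsto\gamma s-s$ is a flat morphism $S\to\mathcal{A}'$,
and $S^\gamma$, the inverse image of the zero section, is flat over $B$.
Its thickness is therefore at most that of its geometric generic fibre, which is bounded by Step 2.
\end{proof}

We can now finish the proof of Theorem \ref{fixed}. Let $\rho$ be large.
At every smooth closed point of $\bar X_k$ fixed by $\gamma$, the divisor $\Theta_k$ has multiplicity at least $c_5\sqrt\rho$.
On the boundary this holds by the definition of $\Theta$.
In the interior it follows by applying \eqref{eqn:interior} to a general smooth arc through the point.

Let $a$ be an arc centered at a fixed point $x\in\Delta(k)$.
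Let $\theta$ be an equation of $\Theta_k$ on a smooth affine neighbourhood of $x$.
Put $\mathfrak{r}=\sqrt{I_\gamma}$ and $m=\lfloor c_5\sqrt\rho/n\rfloor$.
By the Zariski--Nagata theorem \cite{EH}, the multiplicity bound means that $\theta$ lies in the symbolic power $\mathfrak{r}^{(nm)}$.
Hochster and Huneke \cite{HH} proved that $\mathfrak{r}^{(nm)}\subset\mathfrak{r}^m$
for every radical ideal of a regular ring of dimension $\leq n$ containing a field.
With Lemma \ref{thickness} we conclude that
\[
\ord_a\Theta_k\geq m\cdot\ord_a\mathfrak{r}\geq\frac{m}{C_2}\,\ord_aI_\gamma .
\]
Together with \eqref{eqn:interior}, this proves Theorem \ref{fixed}. \qed

\appendix

\section{Pluricanonical forms on finite quotients}

This appendix is independent of modular varieties.
Let $Y$ be a projective variety of dimension $n\geq3$ over $k$ whose only singularities are nodes,
and let $G$ be a finite group acting faithfully on $Y$.
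A $G$-invariant section $\alpha$ of $mK_Y$ descends to a rational $m$-canonical form of the field $k(Y)^G$.
We give two criteria for it to be regular at a divisorial valuation $\nu$ of this field.
We denote by $\nu'$ a valuation of $k(Y)$ over $\nu$, normalized to have value group $\Z$.

\subsection{The tame case}

The following is a relative version of the computation behind Tai's extension criterion \cite{Ta}.

\begin{proposition}\label{tame}
Let $p>2$. Let $\mathcal{Y}$ be a flat projective $R$-scheme with geometrically irreducible fibres of dimension $n\geq3$,
smooth except for nodes as in \S\ref{ssec:cpt}.
Let a finite group $G$ of order prime to $p$ act faithfully on $\mathcal{Y}$ over $R$.
If $\mathcal{Y}_\C/G$ is of general type, then so is $\mathcal{Y}_k/G$.
\end{proposition}

\begin{proof}
Fixed schemes in the smooth locus are smooth over $R$, so $G$ acts faithfully on $Y=\mathcal{Y}_k$.
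Consider the invariant sections of $mK_{\mathcal{Y}/R}$ which define everywhere regular forms on the quotient of the generic fibre.
They form a saturated submodule whose rank is the $m$-th plurigenus of $\mathcal{Y}_\C/G$.
So it suffices to show that the reduction $\bar\alpha$ of such a section $\alpha$ is regular at every $\nu$.

The inertia group of $\nu'$ is cyclic, say of order $e$ and generated by $\gamma$.
Define the \textit{logarithmic order} of an $m$-canonical form along a divisor $t=0$
to be its order relative to $(dt/t\wedge ds_2\wedge\dots\wedge ds_n)^m$, where $t,s_2,\dots,s_n$ are local coordinates.
Tame ramification multiplies logarithmic orders by $e$.
So we must show that $\bar\alpha$ has logarithmic order $\geq me$ at $\nu'$.
Note that any wedge product of $n$ forms $dz/z$ has logarithmic order $\geq0$.

Suppose first that the center of $\nu'$ is not a node. We may assume $e>1$.
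Choose a smooth closed point of the center and lift it to an $R$-point fixed by $\gamma$.
Choose relative coordinates $z_1,\dots,z_n$ vanishing along this $R$-point such that
$\gamma^*z_i=\zeta^{a_i}z_i$ with $0\leq a_i<e$.
Here $\zeta$ is the root of unity by which $\gamma$ acts on a uniformizer of $\nu'$ to first order.
Then $\nu'(z_i)\geq a_i$, and we may assume $a_1>0$.
Write $\alpha=F\,(dz_1\wedge\dots\wedge dz_n)^m$ with $F\in R[[z]]$.

Over $\C$, the substitution
\[
(z_1,\dots,z_n)=(t^{a_1},t^{a_2}s_2,\dots,t^{a_n}s_n)
\]
induces a holomorphic map of generically maximal rank
from a polydisc with coordinates $(t^e,s_2,\dots,s_n)$ to $\mathcal{Y}_\C/G$.
The pullback of $\alpha$ by this map is holomorphic.
It follows that every monomial $z^\beta$ occurring in $F$ satisfies
\[
\sum_ia_i(\beta_i+m)\geq me .
\]
So the reduction $\bar F$ lies in the ideal generated by such monomials.
The logarithmic order of $\bar\alpha$ is then at least $\nu'(\bar F)+m\sum_i\nu'(z_i)\geq me$.

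Suppose next that the center is a node.
The quadratic leading term of its equation is $\gamma$-invariant,
being the leading term of $p$ in the regular local ring of $\mathcal{Y}$.
By the equivariant Morse lemma, $Y$ is \'etale locally given by $\sum_{i=0}^nz_iz_{i^*}=0$.
Here the $z_i$ are eigenfunctions of $\gamma$, the map $i\mapsto i^*$ is an involution, and each $z_iz_{i^*}$ is invariant.
Hence $\mu=\min_i\nu'(z_iz_{i^*})$ is a positive multiple of $e$. Let this minimum be attained at $i=j$.
The local generator $z_{j^*}^{-1}\bigwedge_{i\ne j}dz_i$ of $K_Y$ has logarithmic order at least
\[
\sum_{i=0}^n\nu'(z_i)-\mu\geq\frac{n-1}{2}\,\mu\geq e .
\]
So every section of $mK_Y$ has logarithmic order $\geq me$.
\end{proof}

\subsection{The general case}

The next criterion is much cruder, but it puts no condition on the order of $G$.

\begin{proposition}\label{wild}
Let $\alpha$ be a nonzero $G$-invariant section of $mK_Y$ with divisor $D$. Suppose that
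\[
\ord_aD\geq mn|G|\cdot\ord_aI_\gamma
\]
for every $\gamma\ne1$ and every arc $a$ on $Y$.
Then $\alpha$ is an everywhere regular form on $Y/G$.
\end{proposition}

\begin{proof}
Realize $\nu'$ by a divisor on a normal model over $Y$, and take an arc transversal to it at a general point.
The hypothesis gives
\[
\nu'(D)\geq mn|G|\delta,\qquad\text{where }\delta=\max_{\gamma\ne1}\nu'(I_\gamma).
\]
If the center of $\nu'$ contains a closed point with trivial stabilizer, then $Y\to Y/G$ is \'etale there.
The assertion then holds because nodes are canonical singularities. We may therefore exclude this case.

Let ${\rm Spec}\,O$ be a $G$-stable affine open set meeting the center,
and let $\eta$ be a generator of $K_Y$ at the center.
Let $b_1,\dots,b_n$ be general $k$-linear combinations of a finite set of algebra generators of $O$.
Then $\nu'(b_i-\gamma b_i)=\nu'(I_\gamma)\leq\delta$ for all $i$ and all $\gamma\ne1$. Moreover
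\[
\nu'(db_1\wedge\dots\wedge db_n/\eta)\leq\delta .
\]
Indeed, the left side is $0$ unless the center is a node.
At a node with maximal ideal $\mathfrak{m}$, the image of $\Omega_Y^n$ in $K_Y$ is $\mathfrak{m}K_Y$,
so the left side equals $\nu'(\mathfrak{m})$.
This is $\leq\delta$ because $I_\gamma\subset\mathfrak{m}$ for some $\gamma\neq1$.

Write $\prod_{\gamma\in G}(T-\gamma b_i)=\sum_ja_{ij}T^j$ with $a_{ij}\in O^G$.
Differentiating the relation $\sum_ja_{ij}b_i^j=0$ gives
\[
\prod_{\gamma\ne1}(b_i-\gamma b_i)\,db_i=-\sum_jb_i^j\,da_{ij}.
\]
We take the wedge product of these $n$ identities and expand the right side.
This shows that there are $a_1,\dots,a_n\in O^G$ for which $\beta=da_1\wedge\dots\wedge da_n$ satisfies
\[
\nu'(\beta/\eta)\leq n(|G|-1)\delta+\delta\leq n|G|\delta .
\]
Hence the invariant rational function $\alpha/\beta^m$ is regular at $\nu'$, and so at $\nu$.
The form $\beta$ is regular at $\nu$, because the $a_i$ lie in the valuation ring of $\nu$.
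Therefore $\alpha$ is regular at $\nu$.
\end{proof}

\end{document}
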